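\documentclass[11pt]{article}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\def\proof{\noindent{\em Proof: }}
\def\qed{$\spadesuit$}
\def\ex{{\rm ex}}

\begin{document}
\title{The Second Term in the Richter--Thomassen Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a family of $n$ pairwise intersecting closed Jordan curves in general position, two curves either {\em touch} or share at least two points. The {\em excess} of the family is the number of intersection points beyond these forced ones. We prove a Crossing Lemma for the excess. Suppose that there are $dn$ touchings, where $d$ is larger than an absolute constant, and that no curve has more than $d(\log d)^{O(1)}$ of them. Then the excess is $\Omega(dn\log d/\log\log d)$. For convex curves, and for all curves made of at most $d^{1/4}$ $x$-monotone arcs, it is $\Omega(dn\log d)$, which is best possible for every $d\le n/16$.

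\smallskip
As a corollary, in any family of $n$ pairwise intersecting closed curves in general position, crossings outnumber touchings by a factor of $\Omega(\log n/\log\log n)$. Unlike bounds on this ratio, the bounds on the excess remain meaningful when only a small fraction of the pairs touch.
\end{abstract}

\section{Introduction}

\noindent{\bf Touchings and crossings.}
Let $A$ be a family of $n$ pairwise intersecting closed Jordan curves in the plane. We always assume {\em general position}: no point lies on three curves, and any two curves have finitely many common points. If two curves have only one common point, it is a {\em touching}. All other common points are {\em crossings}. We write $T$ and $X$ for the sets of touchings and crossings.

Richter and Thomassen~\cite{RiT95} conjectured that $|X|+|T|\ge(1-o(1))n^2$. After partial results in \cite{Sa99,Mu02,PRT15}, Pach, Rubin and Tardos~\cite{PRT16} proved this by showing that $|X|/|T|$ tends to infinity with $n$. They stated the bound $|X|/|T|=\Omega((\log\log n)^{1/8})$, and corrected the exponent to $1/12$ in the journal version~\cite{PRT18}. That version also treats curves that need not pairwise intersect; see \cite{Be19} for curves with boundedly many intersections per pair. An example of Fox, Frati, Pach and Pinchasi~\cite{FFPP10} shows that the ratio can be $O(\log n)$.

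\medskip
\noindent{\bf The excess.}
The ratio $|X|/|T|$ is informative only when $|T|$ is nearly quadratic. If $|T|\le n^2/\log n$, then even the bound $|X|=\Omega(|T|\log n)$ follows from the fact that each non-touching pair has two crossings. To measure what the touchings really cost, we subtract these forced crossings and define the {\em excess}
$$\ex(A)=\sum_{\{a,b\}\ {\rm non\mbox{-}touching}}(|a\cap b|-2).$$
The total number of intersection points is then exactly $n(n-1)-|T|+\ex(A)$.

Families of excess zero are essentially arrangements of pairwise intersecting pseudo-circles. Agarwal {\it et al.}~\cite{PseudoCircles} showed that these have $O(n)$ touchings, and Ackerman {\it et al.}~\cite{ADKPR} obtained the sharp bound $2n-2$. This plays the role of Euler's bound for planar graphs, and it is natural to ask for the corresponding Crossing Lemma.

\medskip
\noindent{\bf Our results.}
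Put $d=|T|/n$, and let $\Delta$ be the largest number of touchings on one curve. Logarithms are binary unless written $\ln$.

\begin{theorem}\label{main}
There are absolute constants $\varepsilon>0$ and $d_0$ such that every family $A$ as above with $d\ge d_0$ and $\Delta\le d^{1+\varepsilon}$ satisfies
$$\ex(A)=\Omega\left(\frac{|T|\log d}{\log\left(\frac\Delta d\log d\right)}\right).$$
In particular, $\ex(A)=\Omega(|T|\log d/\log\log d)$ if $\Delta\le d(\log d)^{O(1)}$.
\end{theorem}

There is no condition on $n$ here, so $|T|$ may be anything from linear to quadratic. The denominator disappears when the curves do not turn too often. An arc is {\em $x$-monotone} if it meets every vertical line at most once.

\begin{theorem}\label{monotone}
Under the assumptions of Theorem~\ref{main}, suppose that each curve is the union of at most $d^{1/4}$ $x$-monotone arcs. Then $\ex(A)=\Omega(|T|\log d)$.
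\end{theorem}

After a rotation, this applies to convex curves. The condition on $\Delta$ holds automatically when $|T|\ge n^{2-\varepsilon/2}$. Theorem~\ref{monotone} is tight throughout its range.

\begin{theorem}\label{construction}
For $2\le D\le n/16$, there are $n$ pairwise intersecting closed convex curves in general position with $D\le d\le4D$, $\Delta\le4d$, and excess $O(|T|\log d)$.
\end{theorem}

Thus, for convex curves with $d\ge d_0$ and $\Delta\le d^{1+\varepsilon}$, the smallest possible number of intersection points is $n(n-1)+\Theta(|T|\log d)$. For arbitrary curves with evenly spread touchings, the second term is determined up to a factor of $\log\log d$. The densest case of our theorems improves the ratio in \cite{PRT16,PRT18}, with no assumption on $\Delta$.

\begin{corollary}
Any $n$ pairwise intersecting closed curves in general position satisfy $|X|=\Omega(|T|\log n/\log\log n)$. If each is the union of at most $n^{1/5}$ $x$-monotone arcs, then $|X|=\Omega(|T|\log n)$.
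\end{corollary}

Indeed, if $|T|<n^2/\log n$, use $|X|\ge2\left({n\choose2}-|T|\right)$. Otherwise $\Delta/d\le\log n$, and Theorems~\ref{main} and~\ref{monotone} apply because $|X|\ge\ex(A)$.

\medskip
\noindent{\bf An open problem.}
We expect the following statement, but we have not proved it.

\medskip
\noindent{\bf Conjecture 5.} {\em Every family of pairwise intersecting closed curves in general position with $d\ge d_0$ has excess $\Omega(|T|\log d)$.}

\medskip
Our results fall short of it in two ways: they need an upper bound on $\Delta$, and for curves of arbitrary shape they lose the denominator in Theorem~\ref{main}.

\medskip
\noindent{\bf Overview of the proof.}
In Section~\ref{dense} we pass to a subfamily in which each curve touches a sizable fraction of the others. This rests on a drawing of the touching graph in which most pairs of edges cross evenly. Drawings of this kind were used for pseudo-circles in \cite{PseudoCircles,ADKPR}; we need a local version that tolerates pairs with many crossings.

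In the subfamily, lenses send charges to touchings at many scales, an idea taken from \cite{PRT15,PRT16}. Two observations drive our scheme. First, if a lens has to share its charge among many curves, then these curves form many lenses with each other, and the new lenses compensate the same touchings. Second, two curves that cross only twice cannot form a short lens of the kind we use, so all the charge comes out of the excess. The scales are defined by random samples of curves, in the spirit of \cite{CS89}, in Section~\ref{general}, and by vertical strips in Section~\ref{strips}. Section~\ref{example} adapts the example of \cite{FFPP10}.

\section{A dense subfamily}\label{dense}

We regard the plane as part of the sphere. All curves touching a curve $a$ lie on the same side of it, since they intersect each other. Let $D_a$ be the closed disc on the other side (on either side, if nothing touches $a$). Orient $a$ so that $D_a$ is on its left. If $a$ and $b$ touch, then $D_a\cap D_b$ is just the touching point.

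A tangency between two non-touching curves can be removed locally. We pull the curves apart there, except that, for a pair with no proper crossing, one tangency is replaced by two proper crossings. This preserves $T$ and does not increase $|a\cap b|$ for any pair. Call the resulting family {\em tidy}. In a tidy family, every non-touching pair has an even number of common points. A pair is {\em plain} if it has exactly two common points, both proper crossings.

\begin{lemma}\label{parity}
Color the curves of a tidy family red and blue, and let $G$ be the graph of red--blue touching pairs. Then $G$ can be drawn so that two disjoint edges $ab$ and $a'b'$ cross an even number of times whenever the pairs $aa'$, $ab'$, $ba'$, $bb'$ are all plain.
\end{lemma}

\proof
Represent each curve $u$ by a point $p_u\in u$ that lies on no other curve. Draw the edge $ab$ along $a$ from $p_a$ to the touching point and along $b$ from $p_b$ to the touching point, following the orientations. Perturb slightly to remove overlaps.

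Let $e=ab$ and $e'=a'b'$ be as in the statement, with $a,a'$ red and with touching points $t,t'$. We compute modulo $2$. For an endpoint $u$ of one of these edges and an endpoint $v$ of the other, define the following indicators.
\begin{itemize}
\item $i_{uv}=1$ if the drawn arc of $u$ contains the point where $u$ enters $D_v$.
\item $P_{uv}=1$ if $p_u\in D_v$.
\item $S_u=1$ if the touching point of the other edge lies in $D_u$.
\item $\omega_u=1$ if, walking along $u$ from the touching point of its own edge, we enter the red disc of the other edge before the blue one.
\item $\pi_u$ is defined like $\omega_u$, but the walk starts at $p_u$.
\end{itemize}
The drawn arc of $u$ leaves $D_v$ exactly $i_{uv}+P_{uv}+S_v$ times, modulo $2$. Also, $u$ enters $D_v$ at the point where $v$ leaves $D_u$. Hence the drawn arcs of $u$ and $v$ cross $i_{uv}(P_{vu}+S_u)+i_{vu}(P_{uv}+S_v)$ times. Moreover, $\sum_vi_{uv}=\omega_u+\pi_u$. So the number of crossings of $e$ and $e'$ is
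\begin{equation}\label{count}
\sum_{u\in e,\,v\in e'}(i_{uv}P_{vu}+i_{vu}P_{uv})+\sum_{u\in e\cup e'}S_u(\omega_u+\pi_u).
\end{equation}
We claim that
\begin{equation}\label{identity}
\sum_{u\in e\cup e'}S_u\omega_u=\omega_a+\omega_{a'}.
\end{equation}

If $t\in D_{a'}$, then $\omega_a=\omega_b=0$. If $t\in D_{b'}$, then $\omega_a=\omega_b=1$. Suppose that $t$ is in neither disc. The complement $U$ of $D_a\cup D_b$ is an open disc, whose boundary is traced by $a$ and then by $b$, each from $t$ to $t$. Each $v\in e'$ passes through $U$ along a chord $v^+$ from $a$ to $b$ and along a chord $v^-$ from $b$ to $a$. The curve $a$ enters $D_v$ at $v^+$, and $b$ enters $D_v$ at $v^-$. The four chords do not cross, so their orders along $a$ and along $b$ are opposite.

If $\omega_a=1$, the order along $a$ is $a'^+,a'^-,b'^+,b'^-$, and therefore $\omega_b=0$. If in addition $t'\in U$, then $t'$ lies on two consecutive chords, namely $a'^-$ and $b'^+$, so $\omega_{a'}=1$. If $\omega_a=0$, the order is $b'^+,b'^-,a'^+,a'^-$. Then $\omega_b=1$, and $t'\in U$ implies $\omega_{a'}=0$.

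Thus $\omega_a+\omega_b=1+S_{a'}+S_{b'}$ in all cases, and (\ref{identity}) holds if all four $S_u$ vanish. If $S_a=1$, then $\omega_{a'}=\omega_{b'}=0$, and both sides of (\ref{identity}) equal $\omega_a$. If $S_b=1$, then $\omega_{a'}=\omega_{b'}=1$, and the left side is $\omega_b+S_{a'}+S_{b'}=\omega_a+1$, as required. The remaining cases follow by exchanging $e$ and $e'$.

Substitute (\ref{identity}) into (\ref{count}), and use $\omega_a=\pi_a+i_{aa'}+i_{ab'}$ and its analogue for $a'$. The number of crossings becomes $\sum_{u\in e}\varphi(u,e')+\sum_{v\in e'}\varphi(v,e)$, where
$$\varphi(u,e')=\sum_{v\in e'}i_{vu}P_{uv}+S_u\pi_u+[u\mbox{ is red}]\,\pi_u+i_{a'u}$$
depends only on $u$ and $e'$. Whenever $\varphi(u,e')$ is defined and equals $1$, pull a thin finger of $e'$ over the vertex $p_u$. This changes the parity of the number of crossings of $e'$ with precisely the edges incident to $u$. The resulting drawing has the required property. \qed

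\medskip
We use the following theorem of Pach and T\'oth~\cite{PT05}. {\em If a graph with $N$ vertices of degrees $d_1,\dots,d_N$ is drawn so that at most $x$ pairs of edges cross an odd number of times, then its vertices can be split into two parts of size at least $N/3$ with $O\big(\log N\sqrt{x+\sum d_i^2}\,\big)$ edges between them.}

Put $\lambda=\left(\frac\Delta d\log d\right)^5$. We take $\varepsilon$ small and $d_0$ large, so that $\log^5d\le\lambda\le d^{1/100}$.

\begin{lemma}\label{sub}
Suppose that $\ex(A)\le K|T|$, where $1\le K\le\log d$. Then there is a nonempty subfamily $A'$ with $N$ curves, touching set $T'$, and $Z$ intersection points in all, such that
\begin{enumerate}
\item[(a)] every curve of $A'$ touches at least $d/8$ curves of $A'$;
\item[(b)] $\ex(A')\le4K|T'|$;
\item[(c)] $N\le\lambda d$ and $Z\le\lambda|T'|$.
\end{enumerate}
\end{lemma}

\proof
Color the curves so that at least half of the touchings are red--blue. For $S\subseteq A$, let $e(S)$ count the red--blue touchings in $S$, and put $\psi(S)=e(S)-\ex(S)/(4K)$. Then $\psi(A)\ge dn/4$. For a large constant $C$, let
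$$N_0=\frac{CK\Delta^3\log^2\Delta}{d^2},\qquad f(x)=\frac d8\max\left\{x,\ 2x-N_0^{1/4}x^{3/4}\right\}.$$
Let $A'$ be a minimal nonempty subfamily with $\psi(A')\ge f(|A'|)$. It exists because $A$ satisfies this inequality, and clearly $N\ge2$. Since $f(x)-f(x-1)\ge d/8$, minimality gives (a). Since $\psi(A')>0$, we get (b).

Suppose that $N\ge3N_0$. After tidying, $A'$ has at most $\Delta N/2+\ex(A')=O(K\Delta N)$ non-plain pairs. In the drawing of Lemma~\ref{parity}, therefore, only $O(K\Delta^3N)$ pairs of edges cross oddly, adjacent pairs included. So $A'$ splits into parts of sizes $N_1,N_2\ge N/3$ with
$$B=O\left(\log N\sqrt{K\Delta^3N}\right)\le\frac d{50}N_0^{1/4}N^{3/4}$$
red--blue touchings between them. The last inequality holds for $N=N_0$ if $C$ is large, and hence for all larger $N$. As $N_1^{3/4}+N_2^{3/4}\ge1.17N^{3/4}$, minimality yields
$$\psi(A')<f(N_1)+f(N_2)+B\le f(N),$$
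a contradiction.

Hence $N<3N_0\le\lambda^{4/5}d$. By (a) we have $|T'|\ge Nd/16$, so $Z\le N^2+\ex(A')\le(16N/d+4K)|T'|\le\lambda|T'|$. \qed

\medskip
Theorems~\ref{main} and~\ref{monotone} are trivial if $\ex(A)>|T|\log d$. Otherwise, apply Lemma~\ref{sub} with $K=\max\{1,\ex(A)/|T|\}$. We will show that
\begin{equation}\label{goal}
\ex(A')=\Omega(|T'|L),
\end{equation}
where $L=\log d/\log\lambda$ for Theorem~\ref{main} and $L=\log d$ for Theorem~\ref{monotone}. By (b), this gives $K=\Omega(L)$. For small $\varepsilon$ and large $d_0$ it follows that $K>1$, so $\ex(A)=K|T|=\Omega(|T|L)$. In the next two sections, all curves belong to $A'$.

\section{Proof of Theorem~\ref{main}}\label{general}

We may assume that $A'$ is tidy. Put $k_j=\lambda^{5(j+1)}$, and let $M$ be the largest index with $k_M\le d^{1/3}$. Then $M=\Omega(\log d/\log\lambda)$.

Choose random subfamilies $O_0\supseteq O_1\supseteq\dots\supseteq O_M$, independently for different curves, so that each curve belongs to $O_j$ with probability $1/k_j$. The members of $O_j$ are the {\em $j$-walls}. Their union is connected, because the curves pairwise intersect. A curve outside $O_0$ is {\em free}. Removing the $j$-walls from a free curve breaks it into open arcs, which we call {\em $j$-arcs}. With probability at least $0.9$, the following hold.
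\begin{enumerate}
\item[(W1)] Every curve is touched by a member of $O_M$.
\item[(W2)] For all $j$, every $j$-arc contains at most $\lambda k_j$ touchings.
\end{enumerate}
Indeed, (W1) fails with probability at most $Ne^{-d^{2/3}/8}$. For (W2), there are at most $N^2$ runs of $\lceil4k_j\ln N\rceil\le\lambda k_j$ consecutive touchings along a curve. Each run avoids the $j$-walls with probability at most $N^{-4}$. We assume (W1) and (W2) from now on.

The charging has phases $j=1,\dots,M$. Fix one of them, and let $\beta,\beta'$ be $j$-arcs of different curves. A {\em lens} is a subarc $\sigma$ of $\beta'$ between two consecutive common points with $\beta$. The arc $\beta$ is part of the data of the lens. A {\em rung} of this lens is a $j$-arc $\alpha$ that touches $\beta'$ at a point of $\sigma$ and also touches $\beta$. These two touchings are the {\em ends} of the rung. We count a rung once for every lens to which it belongs.

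Split the rungs of a lens into at most two {\em ladders}, according to whether $\alpha$ meets $\beta$ before or after $\beta'$. Let $H(t)$ be the number of rungs with an end at the touching $t$. A lens is {\em new} if it meets a $(j-1)$-wall, and {\em old} otherwise.

\medskip
\noindent{\bf Charging rule.} Each new lens sends $1/m$ to both ends of each of its rungs, where $m$ is the size of the ladder containing that rung.

\subsection{Total charge sent}

\begin{lemma}\label{out}
The total charge sent in all phases is at most $12\,\ex(A')$.
\end{lemma}

\proof
Each new lens sends at most $4$ in its phase. We first show that a plain pair $b,b'$ has no lens with a rung. Such a lens $\sigma\subset b'$ contains a point of a curve touching $b$, and this point is outside $D_b$. As the pair is plain, $\sigma$ is the whole part of $b'$ outside the interior of $D_b$. By (W1), some member of $O_M$ touches $b$. It lies outside the interior of $D_b$ and intersects $b'$, so it meets $\sigma$. But $\sigma$ avoids the walls of its phase.

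Now let $b,b'$ be free curves with $k\ge4$ common points, and let $\nu_j$ be the number of intersecting pairs of $j$-arcs on $b$ and $b'$. Consider one such pair $\beta,\beta'$, and suppose that it contains $q$ intersecting pairs of $(j-1)$-arcs. The points of $\beta\cap\beta'$ lie on at most $q$ of the $(j-1)$-arcs of $\beta'$. So at most $q-1$ of the lenses that they define on $\beta'$ are new, and the same holds on $\beta$.

Thus $b$ and $b'$ have at most $2(\nu_{j-1}-\nu_j)$ new lenses in phase $j$. Over all phases they have at most $2(k-1)\le3(k-2)$. \qed

\subsection{Total charge received}

The next lemma is the source of all our lenses.

\begin{lemma}\label{quad}
Let $\alpha,\alpha',\beta,\beta'$ be $j$-arcs of four different curves. Suppose that each of $\beta,\beta'$ touches first $\alpha$ and later $\alpha'$. Let $\alpha^*\subset\alpha$ and $\alpha'^*\subset\alpha'$ be the subarcs between these touchings, and suppose that they are disjoint. Then $\alpha$ is a rung of a lens formed by $\beta$ and $\beta'$, with its ends at the endpoints of $\alpha^*$. The same holds for $\alpha'$ and $\alpha'^*$.
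\end{lemma}

\proof
Let $\beta$ touch $\alpha$ at $t$ and $\alpha'$ at $s$, and define $t',s'$ likewise for $\beta'$. By symmetry, we may assume that $t$ precedes $t'$ on $\alpha$. Suppose that the statement fails for $\alpha$. Then we can walk from $t$ along $\beta$, forward or backward, and reach a $j$-wall without meeting $\beta'$. Call this path $\gamma$. Similarly, there is a path $\gamma'$ from $t'$ along $\beta'$ to a $j$-wall that avoids $\beta$.

Join the far endpoints of $\gamma$ and $\gamma'$ by a simple path within the $j$-walls. Together with $\gamma$, $\alpha^*$ and $\gamma'$, it forms a Jordan curve $\Gamma$. Orient $\Gamma$ so that it runs along $\alpha^*$ from $t$ to $t'$. The interior of $\alpha'^*$ is disjoint from $\Gamma$. We show that it lies to the left of $\Gamma$ near $s$ and to the right of $\Gamma$ near $s'$, which is impossible.

Recall that the discs lie to the left of their curves. So at a touching of curves $a$ and $b$, the four half-edges appear counterclockwise in the order: $a$ outgoing, $a$ incoming, $b$ outgoing, $b$ incoming.

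If $\gamma$ goes forward from $t$, it contains $s$, and $\Gamma$ traverses it against the orientation of $\beta$. The disc bounded by the curve of $\beta$ is then on the right of $\Gamma$, so $\alpha'^*$ leaves $s$ to the left. If $\gamma$ goes backward, then by the cyclic order at $t$, the subarc of $\beta$ from $t$ to $s$ starts to the left of $\Gamma$. It never meets $\Gamma$ again, so $s$ is on the left.

If $\gamma'$ goes forward from $t'$, it contains $s'$, and $\Gamma$ traverses it along the orientation of $\beta'$. So $\alpha'^*$ leaves $s'$ to the right. If $\gamma'$ goes backward, the subarc of $\beta'$ from $t'$ to $s'$ starts to the right of $\Gamma$ and stays there. This gives the contradiction.

The statement for $\alpha'$ follows by reflecting the sphere and reversing all orientations. \qed

\begin{claim}\label{share}
If $t$ is an end of a rung in a ladder of size $m$, then $m\le2H(t)$.
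\end{claim}

\proof
Apply Lemma~\ref{quad} to this rung and any other rung of the ladder, in the roles of $\beta$ and $\beta'$. The disjointness condition holds, because the interior of a lens avoids the other arc that defines it. We obtain $m-1$ rungs with an end at $t$, and their other ends are distinct. So $H(t)\ge\max\{1,m-1\}$. \qed

\medskip
To show that $H(t)$ is usually large, we use Frederickson's division theorem~\cite{Fr87}. {\em For $r\le Z$, the edges of a planar graph with $Z$ vertices can be partitioned into $O(Z/r)$ regions, each with $O(r)$ vertices, of which $O(\sqrt r)$ are shared with other regions.}

For each phase $j$, apply it to the arrangement of $A'$ with $r=\ell^2$, where $\ell=k_j/100$. This is done before the walls are chosen. Every curve has at least $N-1\ge d/8$ vertices and $r\le d^{2/3}$, so no curve lies within one region. Delete the shared vertices, and cut the curves further, between vertices, into {\em pieces} with at most $\ell$ vertices each. Every piece lies in one region, each region has $O(\ell)$ pieces, and intersecting pieces lie in the same region. Altogether there are $O(Z/\ell)$ pieces, and $O(Z)$ pairs of pieces share a region.

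Call a touching {\em safe} in phase $j$ if it was not deleted, its two curves are free, and its two pieces avoid the $j$-walls. The number of deleted touchings is $O(Z/\ell)\le|T'|/100$. Any other touching is unsafe with probability at most $2/k_0+2\ell/k_j\le0.03$. By Markov's inequality, we can fix the walls so that (W1) and (W2) hold and, on average over the phases, at most $|T'|/10$ touchings are unsafe.

\begin{claim}\label{many}
There is an absolute constant $c>0$ such that, in phase $j$, all but at most $|T'|/10$ of the safe touchings satisfy $H(t)\ge ck_j/\lambda^2$.
\end{claim}

\proof
It suffices to find a touching with $H(t)=\Omega(\ell/\lambda^2)$ in any set $W$ of more than $|T'|/10$ safe touchings. Consider the pairs $(t,s)$ of points of $W$ that lie on a common piece, with $t$ before $s$. There are $O(\lambda|T'|/\ell)$ pieces, so by convexity there are $\Omega(|T'|\ell/\lambda)$ such pairs.

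Let $\alpha$ and $\alpha'$ be the other pieces through $t$ and $s$. They lie in the same region. The {\em type} of $(t,s)$ consists of $\alpha$, $\alpha'$, and the component of $\alpha\setminus\alpha'$ containing $t$. There are $O(Z)=O(\lambda|T'|)$ types, so some type has $m=\Omega(\ell/\lambda^2)$ pairs.

These pairs lie on distinct curves, since two curves touch at most once. Any two of them satisfy the assumptions of Lemma~\ref{quad}, applied to the $j$-arcs containing the four pieces. Fixing one pair $(t,s)$ and varying the other, we get $H(t)\ge m-1$. \qed

\begin{claim}\label{old}
In phase $j$, at most $|T'|/10$ touchings are ends of $ck_j/(2\lambda^2)$ or more rungs of old lenses.
\end{claim}

\proof
A lens is determined by its starting point and the curve containing it, so there are at most $2Z\le2\lambda|T'|$ lenses. An old lens lies in a $(j-1)$-arc. By (W2), it has at most $\lambda k_{j-1}=k_j/\lambda^4$ rungs. Hence the rungs of old lenses have at most $4|T'|k_j/\lambda^3$ ends in total. The number of touchings in question is therefore $O(|T'|/\lambda)$. \qed

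\subsection{Wrap up}

Let $t$ be a safe touching that is not an exception in Claim~\ref{many} or Claim~\ref{old}. At least $H(t)/2$ of the rungs ending at $t$ belong to new lenses. By Claim~\ref{share}, each of them brings at least $1/(2H(t))$ to $t$. So $t$ receives at least $1/4$ in the phase.

On average over the phases, this applies to at least $0.7|T'|$ touchings. The total charge is thus at least $M|T'|/6$, and Lemma~\ref{out} gives $\ex(A')\ge M|T'|/72$. This proves (\ref{goal}) and Theorem~\ref{main}. \qed

\section{Proof of Theorem~\ref{monotone}}\label{strips}

Here we work with the original curves of $A'$, without tidying. Delete the endpoints of their monotone arcs, and cut further, between intersection points, into open $x$-monotone {\em pieces} with fewer than $d/8$ intersection points each. Since $N\le16|T'|/d$, the number of pieces is
$$n'\le Nd^{1/4}+O(Z/d)=O(|T'|d^{-3/4}),$$
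and at least half of the touchings survive. Along a piece, the disc of its curve lies either always above or always below. We call this the {\em kind} of the piece. All pieces touching a given piece are of the opposite kind and lie on the same side of it.

Build a balanced binary tree whose leaves, all at height $0$, are the distinct $x$-coordinates of the touchings in increasing order. Nodes with a single child are allowed. As $|T'|\le N^2$, the tree has height $J\le3\log d$. Write $h(u)$ for the height of a node $u$, and identify $u$ with the smallest closed interval containing its leaves. A piece {\em spans} $u$ if its projection to the $x$-axis contains $u$.

Suppose that a piece $\beta$ touches $\alpha$ at $t$ and touches $\alpha'$ further to the right, at $t'$. Let $u$ be the lowest node containing both $x$-coordinates. If all three pieces span $u$, we call $(\alpha,\beta,\alpha')$ a {\em triple} with node $u$ and {\em ends} $t,t'$. At $t$ the piece $\alpha$ is closer to $\beta$ than $\alpha'$ is, and at $t'$ the opposite holds. So $\alpha$ and $\alpha'$ cross properly over $u$. Triples with the same $\alpha$, $\alpha'$ and $u$ form a {\em class}.

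Two pieces of the same kind {\em branch} at a node $v$ if they cross properly over both children of $v$. The {\em source} of a triple $(\alpha,\beta,\alpha')$ with node $u$ is the lowest proper ancestor of $u$ at which $\alpha$ and $\alpha'$ branch, if there is one.

\medskip
\noindent{\bf Charging rule.} Consider a triple $(\alpha,\beta,\alpha')$ with node $u$ and source $v$, in a class of size $m$. The branching of $\alpha,\alpha'$ at $v$ sends $2^{-(h(v)-h(u))/10}/m$ to both ends of the triple.

\subsection{Total charge sent}

\begin{lemma}\label{out2}
The total charge sent is $O(\ex(A'))$.
\end{lemma}

\proof
Fix a branching of $\alpha,\alpha'$ at $v$. Below each child of $v$, at most one node of any given height is the node of a triple charged by this branching. Otherwise $\alpha,\alpha'$ would also branch at the lowest common ancestor of two such nodes, which is lower than $v$. So the branching serves at most four classes at each height, and it sends at most $8\sum_{i\ge1}2^{-i/10}=O(1)$.

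Two curves with $k\ge3$ common points account for at most $k-1\le2(k-2)$ branchings. Suppose that two curves $b,b'$ with only two common points have pieces that branch. Both common points are then proper crossings of these pieces. As the pieces are of the same kind, one of them, say that of $b'$, runs outside $D_b$ between the two crossings. This piece contains all of $b'\setminus D_b$. It therefore meets each of the at least $d/8$ curves that touch $b$, contrary to the choice of the pieces. \qed

\subsection{Total charge received}

\begin{lemma}\label{in2}
Every end of a triple in a class of size at least $\sqrt d$ receives a charge of $\Omega(\log d)$.
\end{lemma}

\proof
Fix such an end $t$. Among the classes that have a node of height $j$ and contain a triple with end $t$, let $m_j$ be the largest size, or $0$ if there is no such class. Let $H_j$ be the number of triples with end $t$ that have a source of height at most $j$.

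We claim that $H_j\ge m_j-1$. Take two triples $(\alpha,\beta,\alpha')$ and $(\alpha,\beta',\alpha')$ of one class, with node $u$. The pieces $\beta,\beta'$ touch $\alpha$ over the left child of $u$, and they touch $\alpha'$ over the right child. Hence they form a triple with middle piece $\alpha$ and another with middle piece $\alpha'$, and they branch at $u$. Both new triples have sources of height at most $h(u)$, and each end of $(\alpha,\beta,\alpha')$ is an end of one of them. Varying $\beta'$ proves the claim.

Put
$$F_j=\max\left\{1,\ \max_{i\le j}m_i2^{-i/10}\right\},\qquad s_j=\frac{2^{-j/10}}{F_{j-1}}\quad(1\le j\le J),\qquad s_{J+1}=0.$$
Note that $F_0=1$ and $s_{j+1}\le2^{-1/10}s_j$. A triple with end $t$ and source of height $j$ brings at least $s_j$ to $t$. By partial summation, $t$ receives at least
$$\sum_{j=1}^JH_j(s_j-s_{j+1})\ge(1-2^{-1/10})\sum_{j=1}^JH_js_j.$$
If $F_j>F_{j-1}$, then $F_j=m_j2^{-j/10}$ and $m_j\ge2$, so
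$$H_js_j\ge\frac{F_j}{2F_{j-1}}\ge\frac12\ln\frac{F_j}{F_{j-1}}.$$
The charge is therefore $\Omega(\ln F_J)$, and $F_J\ge\sqrt d\,2^{-J/10}\ge d^{1/5}$. \qed

\subsection{Wrap up}

Let $W$ be the set of surviving touchings to which Lemma~\ref{in2} does not apply, and suppose that $|W|\ge|T'|/4$. For $t\in W$, take the highest node $u$ that contains the $x$-coordinate of $t$ and is spanned by both pieces through $t$. For one of these pieces, say $\beta$, it is a maximal spanned node. Assign $t$ to the group $(\beta,u)$.

A piece has $O(J)$ maximal spanned nodes, so there are $O(Jn')$ groups. Any two touchings in a group are the ends of a triple. By convexity, we obtain $\Omega(|T'|d^{3/4}/J)$ triples with both ends in $W$. On the other hand, there are only $O(JZ)$ classes, since the two outer pieces of a class cross over its node. So one of these triples lies in a class of size $\Omega(d^{3/4}/(J^2\lambda))>\sqrt d$, a contradiction.

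Hence at least $|T'|/4$ touchings receive $\Omega(\log d)$ each. With Lemma~\ref{out2}, this proves (\ref{goal}) and Theorem~\ref{monotone}. \qed

\section{Proof of Theorem~\ref{construction}}\label{example}

Let $m$ be the power of two with $4D\le m<8D$. We first draw a {\em block} of $m$ red and $m$ blue graphs of smooth functions, with the red ones above the axis and the blue ones below it. Initially, the functions are distinct constants.

List the pairs in $\{0,\dots,m-1\}^2$ in the order obtained by interleaving binary digits. Every dyadic square then occupies consecutive positions in the list. To process a pair $(i,i')$, move the $i$th red graph and the $i'$th blue graph next to the axis, crossing the graphs of their own color that lie in between. Let the two touch once, on the axis. When the list is finished, restore the initial constants with $O(m^2)$ further crossings.

Each red graph touches each blue one, and any two graphs of the same color cross. To count the crossings, note that the first use of a graph costs fewer than $m$. At a later use, the graph crosses just those of its color that were used since its previous use. Suppose that the two uses lie in the same dyadic square of side $2^{s+1}$, but not in the same one of side $2^s$. Then the move costs fewer than $2^{s+1}$ crossings, and each color has at most $m^2/2^s$ such moves. So the block has $O(m^2\log m)$ crossings.

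Take $\lfloor n/(2m)\rfloor$ such blocks, and let each remaining curve be a block consisting of one constant function. Give the blocks distinct angles $\theta_i$. Any two of the functions $\cos(\theta-\theta_i)$ agree at exactly two angles, where they cross transversally, and no three agree at the same angle. Choose a closed interval $I$ of angles that avoids all these crossings. Regard the functions of each block as periodic functions of $\theta$ that are constant outside $I$.

Represent a function $g$ of block $i$ by the curve with polar equation
$$\rho=R+\cos(\theta-\theta_i)+\eta g(\theta).$$
For small $\eta>0$, curves from different blocks cross exactly twice, outside $I$, and the family is in general position. For large $R$, all curves are convex.

We have $\Delta=m$ and $|T|=\lfloor n/(2m)\rfloor m^2$, so $m/4\le d\le m/2$. Only pairs within a block contribute to the excess, which is therefore $O(|T|\log m)=O(|T|\log d)$. \qed

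\begin{thebibliography}{99}

\bibitem{ADKPR} E. Ackerman, G. Dam\'asdi, B. Keszegh, R. Pinchasi and R. Raffay, The maximum number of digons formed by pairwise crossing pseudocircles, arXiv:2412.10023.

\bibitem{PseudoCircles} P. K. Agarwal, E. Nevo, J. Pach, R. Pinchasi, M. Sharir and S. Smorodinsky, Lenses in arrangements of pseudo-circles and their applications, {\it J. ACM} 51 (2004), 139--186.

\bibitem{Be19} M. Bechler-Speicher, A crossing lemma for families of Jordan curves with a bounded intersection number, arXiv:1911.07287.

\bibitem{CS89} K. L. Clarkson and P. W. Shor, Applications of random sampling in computational geometry, II, {\it Discrete Comput. Geom.} 4 (1989), 387--421.

\bibitem{FFPP10} J. Fox, F. Frati, J. Pach and R. Pinchasi, Crossings between curves with many tangencies, in {\it An Irregular Mind}, Bolyai Soc. Math. Stud. 21, Springer, 2010, 251--260.

\bibitem{Fr87} G. N. Frederickson, Fast algorithms for shortest paths in planar graphs, with applications, {\it SIAM J. Comput.} 16 (1987), 1004--1022.

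\bibitem{Mu02} D. Mubayi, Intersecting curves in the plane, {\it Graphs Combin.} 18 (2002), 583--589.

\bibitem{PRT15} J. Pach, N. Rubin and G. Tardos, On the Richter--Thomassen conjecture about pairwise intersecting closed curves, {\it Combin. Probab. Comput.} 25 (2016); arXiv:1412.6676.

\bibitem{PRT16} J. Pach, N. Rubin and G. Tardos, Beyond the Richter--Thomassen conjecture, {\it Proc. 27th ACM-SIAM Symposium on Discrete Algorithms}, 2016; arXiv:1504.08250.

\bibitem{PRT18} J. Pach, N. Rubin and G. Tardos, A crossing lemma for Jordan curves, {\it Adv. Math.} 331 (2018), 908--940.

\bibitem{PT05} J. Pach and G. T\'oth, Disjoint edges in topological graphs, in {\it Combinatorial Geometry and Graph Theory}, Lecture Notes in Comput. Sci. 3330, Springer, 2005, 133--140.

\bibitem{RiT95} R. B. Richter and C. Thomassen, Intersections of curve systems and the crossing number of $C_5\times C_5$, {\it Discrete Comput. Geom.} 13 (1995), 149--159.

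\bibitem{Sa99} G. Salazar, On the intersections of systems of curves, {\it J. Combin. Theory Ser. B} 75 (1999), 56--60.

\end{thebibliography}
\end{document}
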